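# The mass trichotomy for the critical degenerate Keller–Segel equation, without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Keller–Segel equation on $\mathbb R^d$, $d\ge3$, with the critical diffusion exponent $2-2/d$, for bounded data of finite second moment. We prove that every solution of supercritical mass blows up in finite time. At the critical mass, every solution converges after rescaling to the stationary profile, and we determine its spatial scale up to constants. It converges to a stationary state if and only if the $d$-th moment of the datum is finite. Below the critical mass, every solution is asymptotically self-similar.

## 1. Introduction

Let $d\ge3$ and $m=2-2/d$, and let $K(x)=c_d|x|^{2-d}$ be the fundamental solution of $-\Delta$. We study

$$\partial_t\rho=\Delta\rho^m-\nabla\cdot(\rho\nabla c),\qquad c=K*\rho, \tag{1}$$

with data

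$$0\le\rho_0\in L^\infty\cap L^1\big((1+|x|^2)dx\big),\qquad \int\rho_0=M>0,\qquad \int x\rho_0=0. \tag{2}$$

The last condition only fixes the origin. Write $T$ for the maximal existence time and

$$F[\rho]=\frac1{m-1}\int\rho^m-\frac12\int\rho c,\qquad R(t)^2=\int|x|^2\rho(t).$$

### Previous results

Blanchet, Carrillo and Laurençot [BCL] found a critical mass $M_c$. Solutions are global if $M\le M_c$. For $M>M_c$ there are data with $F<0$, and these blow up. At mass $M_c$ there is a compactly supported stationary state $Q$, together with its dilates. They left three questions open.

1. **Can a solution with $M>M_c$ and positive energy be global?** Bedrossian and Kim [BK] excluded this for continuous radial data with $\rho_0(0)>0$.
2. **What happens as $t\to\infty$ when $M=M_c$, and is $R(t)$ bounded?** Yao [Y] proved a uniform $L^\infty$ bound. For radial, continuous, compactly supported data she proved convergence to a dilate of $Q$.
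3. **Does the self-similar solution attract all solutions when $M<M_c$?** Yao [Y] proved this for continuous compactly supported data that are radial or have small mass.

The radial proofs use a comparison principle for the mass in centred balls, which is unavailable without symmetry. The non-radial cases of the first two questions are listed as open in the survey [CCY, §2.2], and I know of no later solution.

### The result

Normalise $Q$ to be centred with $\int|x|^2Q=1$.

**Theorem.** *Let $\rho$ solve (1)–(2).*

**(A)** *If $M>M_c$, then $T<\infty$ and $\|\rho(t)\|_m\to\infty$ as $t\uparrow T$.*

**(B)** *If $M=M_c$, then $R(t)^d\rho(t,R(t)\,\cdot)\to Q$ in $L^q$ for all $1\le q<\infty$. Moreover, for some $C=C(\rho_0)$ and all $t\ge1$,*

$$C^{-1}\Lambda(t)\le R(t)^d\le C\Lambda(t),\qquad \Lambda(t):=\int\min\{|x|^d,t\}\,\rho_0(x)\,dx. \tag{3}$$

*Thus $\rho(t)$ converges to a dilate of $Q$ if $\int|x|^d\rho_0<\infty$. Otherwise $R(t)\to\infty$ and $\|\rho(t)\|_\infty\to0$.*

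**(C)** *If $M<M_c$, then $t\rho(t,t^{1/d}\,\cdot)$ converges in $L^q$, $1\le q<\infty$, to the radial self-similar profile of mass $M$.*

Parts (A) and (B) are the main results, and (C) is a by-product. To my knowledge, (3) and the spreading alternative are new even for radial data. For example, a tail $\rho_0\asymp|x|^{-d-\alpha}$ with $2<\alpha<d$ gives $R^d\asymp t^{1-\alpha/d}$. In dimension two, critical solutions of finite second moment instead concentrate [BCM, BC].

### Method

Calvez, Carrillo and Hoffmann [CCH] use Euler's identity for the homogeneous functional $F$ to show that stationary states have zero energy and hence optimise a Hardy–Littlewood–Sobolev (HLS) inequality. We apply that identity along the flow, to subtract the contribution of dilations from the dissipation. Every global solution then yields a sequence of approximate self-similar profiles.

For $M>M_c$ the energy gives no compactness for this sequence. We classify its limits as measures by an infinitesimal form of continuous Steiner symmetrisation. That symmetrisation [Br] was applied to exact stationary states in [CHVY], and to dissipation estimates in one dimension in [Sh]. A neck estimate then handles concentration. The law (3) also requires a Łojasiewicz inequality at $Q$.

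Throughout, $C$ and $\gamma$ denote large and small positive constants. Narrow convergence means convergence against bounded continuous functions.

## 2. Known facts and a monotonicity formula

Call $\rho\ge0$ *admissible* if $\rho\in L^\infty\cap L^1((1+|x|^2)dx)$ and $f:=\rho^{m-1/2}\in H^1$. Put

$$p=\tfrac m{m-1}\rho^{m-1},\qquad w=\nabla p-\nabla c,\qquad D_\lambda[\rho]=\int\rho\,|w+\lambda x|^2,$$

where $\sqrt\rho\,\nabla p$ means $\frac{2m}{2m-1}\nabla f$. Then $\rho=S(p)$, where $S(h)=(\frac{m-1}mh_+)^{d/(d-2)}$ is convex and $C^1$.

We use the following results of [BCL, BRB]; see also the summary in [BK, §1].

**(K1)** There is a unique maximal weak solution $\rho\in C([0,T);L^1((1+|x|^2)dx))$. It is bounded on compact time intervals, conserves mass and centre of mass, and is admissible for a.e. $t$. It satisfies
$$F[\rho(t)]+\int_s^tD_0[\rho]\le F[\rho(s)]\quad(s\le t),\qquad (R^2)'=2(d-2)F[\rho].$$
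If $T<\infty$, then $\|\rho(t)\|_m\to\infty$. If $M\le M_c$, then $T=\infty$. (The extra hypothesis $\nabla\rho_0^m\in L^2$ in [BCL] holds after restarting at almost any positive time.)

**(K2)** Every density of mass $M$ satisfies
$$F[\rho]\ge\frac{1-(M/M_c)^{2/d}}{m-1}\int\rho^m .$$
The state $Q$ is bounded, radial, nonincreasing and compactly supported. It has mass $M_c$ and zero energy, and $Q=S(h_Q)$ with $h_Q=K*Q-\mu_0$ for some $\mu_0>0$.

Equation (1) is invariant under $\rho\mapsto r^d\rho(r^dt,rx)$. The dilation $r^d\rho(r\,\cdot)$ multiplies $F$ by $r^{d-2}$ and $D_0$ by $r^{2d-2}$. We also use the elementary bounds

$$\|K*g\|_\infty\le C\|g\|_1^{2/d}\|g\|_\infty^{1-2/d},\qquad \|\nabla K*g\|_\infty\le C\|g\|_1^{1/d}\|g\|_\infty^{1-1/d}, \tag{4}$$

and the weak formulation, for test functions of at most quadratic growth,

$$\frac d{dt}\int\rho\Phi=\int\rho\,\mathcal L\Phi,\qquad \mathcal L=\partial_t+\rho^{m-1}\Delta+\nabla c\cdot\nabla . \tag{5}$$

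Suppose that $T=\infty$. Then $F[\rho(t)]\ge0$, since otherwise $R^2$ would become negative. Define

$$\hat\rho(t)=R^d\rho(t,R\,\cdot),\qquad G=F[\hat\rho]=R^{d-2}F[\rho],\qquad \lambda(t)=(d-2)G,\qquad \mathcal D=D_{\lambda(t)}[\hat\rho].$$

Euler's identity reads $\int\rho\,w\cdot x=-(d-2)F[\rho]$. Since $\int|x|^2\hat\rho=1$, it gives $\mathcal D=D_0[\hat\rho]-\lambda^2$. By (K1), in the sense of distributions,

$$(R^d)'=d(d-2)G,\qquad G'\le-R^{-d}\mathcal D. \tag{6}$$

Hence $\lambda(t)$ decreases to some $\lambda_\infty\ge0$, the function $R$ is nondecreasing, and $R^d\le C(1+t)$. So $\tau=\int_0^tR^{-d}$ tends to infinity, while $\int\mathcal D\,d\tau<\infty$.

Moreover $\partial_\tau\hat\rho=\nabla\cdot(\hat\rho(\hat w+\lambda x))$. The $\tau$-derivative of $\int\phi\hat\rho$ is therefore at most $\|\nabla\phi\|_\infty\sqrt{M\mathcal D}$ in absolute value. Choosing good times in $\tau$-intervals of length one, we obtain:

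**(P)** *For every $t_n\to\infty$ there are $s_n\to\infty$ such that $\hat\rho(s_n)$ is admissible, $\mathcal D(s_n)\to0$, $D_0[\hat\rho(s_n)]$ is bounded, and $\hat\rho(s_n)$ and $\hat\rho(t_n)$ have the same narrow limit points.*

## 3. Approximate self-similar profiles

### 3.1 Symmetry

Fix an admissible $\rho$ and a unit vector $e$. Equip $\Gamma=\{(x,h):0<h<\rho(x)\}$ with Lebesgue measure. On almost every line parallel to $e$, the function $\rho$ is continuous and vanishes at infinity.

For a.e. $(x,h)\in\Gamma$, let $I(x,h)$ be the maximal open segment through $x$, parallel to $e$, on which $\rho>h$. Let $\zeta(x,h)$ be the $e$-coordinate of its midpoint. Put $\Gamma^\ell=\{(x,h):I(x,h)\subset B_\ell\}$.

**Lemma 1.** *For all $\lambda\ge0$ and $\ell>0$,*
$$\iint_{\Gamma^\ell\times\Gamma^\ell}(\zeta-\zeta')^2\le C_d\,\ell^d\Big(D_\lambda[\rho]\int|x|^2\rho\Big)^{1/2}.$$

*Proof.* We integrate over $\Gamma$ one segment at a time. On each segment $\zeta$ is constant and equals the mean of $x\cdot e$. Also $p$ has equal values at the two endpoints. Therefore
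$$\int_\Gamma\zeta\,(x\cdot e)=\int_\Gamma\zeta^2\le\int|x|^2\rho,\qquad \int_\Gamma\zeta\,\partial_ep=0.$$
By Cauchy–Schwarz and the oddness of $\nabla K$,
$$\Big(D_\lambda\int|x|^2\rho\Big)^{1/2}\ge\int_\Gamma\zeta\,e\cdot(w+\lambda x)\ge\frac12\iint_{\Gamma\times\Gamma}(\zeta-\zeta')(-\partial_eK)(x-x').$$
The last integral converges absolutely because $|\nabla K|*\rho$ is bounded.

Consider segments $I,I'$ on lines at distance $a>0$, and put $b=\zeta-\zeta'$. Up to a positive dimensional constant, their contribution is
$$b\int_0^\infty\frac{u}{(u^2+a^2)^{d/2}}\big[\theta(u-b)-\theta(u+b)\big]\,du .$$
Here $\theta$ is the convolution of the indicators of the centred intervals of lengths $|I|$ and $|I'|$. It is even and nonincreasing in $|u|$. So the bracket has the sign of $b$, and every contribution is nonnegative.

If $I,I'\subset B_\ell$, then $u^2+a^2\le4\ell^2$ wherever the bracket is nonzero. The contribution is then at least
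$$(2\ell)^{-d}\,b\int_{\mathbb R}u\,\theta(u-b)\,du=(2\ell)^{-d}b^2|I||I'|.$$
Summing over pairs of segments, and integrating over lines and levels, proves the lemma. ∎

**Lemma 2.** *Let $\rho_n$ be admissible of mass $M$, with $\rho_n\to\nu$ narrowly. Suppose $\lambda_n\ge0$ and $D_{\lambda_n}[\rho_n]\int|x|^2\rho_n\to0$. Then $\nu=a\delta_{x_0}+V\,dx$, where $a\ge0$ and $V$ is radial and nonincreasing about $x_0$.*

*Proof.* Fix $e$. A segment not contained in $B_\ell$ has at least a third of its length outside $B_{\ell/2}$. Hence $|\Gamma_n\setminus\Gamma_n^\ell|\le3\int_{|x|>\ell/2}\rho_n$, which is uniformly small for large $\ell$. The laws of $\zeta_n$ are thus tight. By Lemma 1, along a subsequence they converge to $M\delta_b$ for some $b\in\mathbb R$.

Translate each segment by $(b-\zeta_n)e$. The displacement tends to zero in measure, so the resulting densities still converge to $\nu$. They are superpositions of segments centred on the hyperplane $\{x\cdot e=b\}$. Thus $\nu$ is symmetric about this hyperplane, and $(x\cdot e-b)\partial_e\nu\le0$ as a distribution.

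This holds for every $e$. The isometries preserving a finite nonzero measure form a compact group, which has a fixed point $x_0$. All these hyperplanes contain $x_0$. So $\nu$ is radial about $x_0$, with nonpositive radial derivative away from $x_0$. ∎

### 3.2 Regions of small mass

**Lemma 3.** *There is $\eta_0(d)>0$ with the following property. Let $\rho$ be admissible, let $\psi\ge0$ be bounded and Lipschitz, and suppose $\eta:=\int_{\{\psi>0\}}\rho\le\eta_0$. Then, with $\phi=\psi^{d-1}$,*
$$\int|\nabla(\phi f)|^2+\int\phi^2\rho^{m+1}+\int\phi^2\rho|\nabla c|^2\le C_\psi\big(D_0[\rho]+\eta^{2m-1}\big).$$

*Proof.* Call the three integrals $X,Y,W$, and put $Z=\int|\nabla\phi|^2\rho^{2m-1}$. Expanding the square and using $-\Delta c=\rho$ gives
$$\int\phi^2\rho|w|^2=\int\phi^2\rho|\nabla p|^2+W-2Y+4\int\phi\rho^m\nabla\phi\cdot\nabla c .$$
The last term is at most $W/2+8Z$ in absolute value. Hence $X+W\le C_d(D_0+Y+Z)$.

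By the Hölder and Sobolev inequalities,
$$Y=\int(\phi f)^2\rho^{2/d}\le C_d\,\eta^{2/d}X .$$
By the Hölder and Young inequalities, for any $\varepsilon>0$,
$$Z\le C_\psi\int\psi^{2d-4}\rho^{2m-1}\le C_\psi Y^{\frac{d-2}{d-1}}\eta^{\frac1{d-1}}\le\varepsilon X+C_{\psi,\varepsilon}\,\eta^{2m-1}.$$
Take $\eta_0$ and $\varepsilon$ small and absorb the multiples of $X$. ∎

**Lemma 4 (neck estimate).** *There are $\eta_1\in(0,M/2)$ and $C$, depending only on $d$ and $M$, with the following property. If $\rho$ is admissible of mass $M$ and $\int_{|x|>1}\rho\le\eta_1$, then*
$$a_k:=\int_{2^k\le|x|<2^{k+1}}\rho\le C\big(2^{-k}+2^{(2d-2)k}D_0[\rho]\big)\qquad(k\ge0).$$

*Proof.* Let $k\ge2$. Dilate so that the $k$-th annulus becomes $A=\{1\le|x|<2\}$, and put $A'=\{\frac12<|x|<4\}$.

On $A$, the mass in $B_{1/4}$ creates a field of size at least $\gamma M$. The mass outside $B_{1/4}\cup A'$ creates a field of size at most $C\eta_1$. For small $\eta_1$ it follows that
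$$\int_A\rho\le C\int_A\rho|\nabla c|^2+C\int_A\rho\,|\nabla K*(\rho1_{A'})|^2 .$$
By the HLS and Hölder inequalities, the last integral is at most
$$C\|\rho1_{A'}\|_{3d/(d+2)}^3\le CM^{2/d}\int_{A'}\rho^{m+1}.$$
Apply Lemma 3 with $\psi=1$ on $A'$ and $\psi$ supported in $\{\frac14\le|x|\le8\}$. Undoing the dilation gives
$$a_k\le C2^{(2d-2)k}D_0[\rho]+C\eta_1^{2m-2}\sum_{|j-k|\le2}a_j .$$

For any $D>D_0[\rho]$, the number $\Sigma=\sup_{k\ge0}a_k/(2^{-k}+2^{(2d-2)k}D)$ is finite. Since $a_0,a_1\le M$, we get $\Sigma\le C+C\eta_1^{2m-2}\Sigma$. Take $\eta_1$ small and let $D\downarrow D_0[\rho]$. ∎

### 3.3 Radial profiles

For $\lambda\ge0$, a *$\lambda$-profile* is a nonzero, radial, nonincreasing $V\in L^1\cap L^m$ such that
$$\nabla V^m=V\nabla(K*V)-\lambda xV\quad\text{in }\mathcal D'(\mathbb R^d\setminus\{0\}).$$
Thus $Q$ is a $0$-profile, and the self-similar profile in (C) is a $1/d$-profile. If $V$ is a $\lambda$-profile, then $r^dV(r\,\cdot)$ is an $r^d\lambda$-profile.

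The next lemma is a stationary form of radial mass comparison (cf. [Y, BK]). We prove it without assuming boundedness.

**Lemma 5.** *Every profile has mass at most $M_c$. If its mass is $M_c$, then $\lambda=0$ and it is a dilate of $Q$. For each $\lambda>0$ there is at most one $\lambda$-profile of a given mass.*

*Proof.* By the equation, $V$ is continuous away from the origin. For $0<s<M$, let $z(s)$ be the volume of the centred ball of mass $s$. Let $y(s)=z(s)V$, with $V$ evaluated on the boundary of that ball. Then $0<y\le s$, $y(M^-)=0$ and $z'=z/y$. Newton's theorem turns the equation into
$$(y^m)'=my^{m-1}-\kappa(s+d\lambda z),\qquad\kappa=d^{-2}|B_1|^{-2/d}.$$

Take two profiles with masses $M_1\ge M_2$. On $(0,M_2)$ set $J=(y_1^m-y_2^m)z_2^{1-m}$. Differentiation gives
$$J'=-z_2^{1-m}\big[y_2^{m-1}H(y_1/y_2)+\kappa d(\lambda_1z_1-\lambda_2z_2)\big], \tag{7}$$
where $H(\theta)=1-m\theta^{m-1}+(m-1)\theta^m$. This function is nonnegative and vanishes only at $\theta=1$.

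By Hölder's inequality, $|J(s)|\le s^mz_2^{1-m}$ is at most the integral of $V_2^m$ over the ball of volume $z_2(s)$. Hence $J(0^+)=0$.

First take $V_2=Q$. Then $J'\le0$. But $J(M_c^-)\ge0$, with strict inequality if $M_1>M_c$. So $J\equiv0$, $M_1=M_c$, $\lambda_1=0$ and $y_1=y_2$. Then $z_1/z_2$ is constant, so $V_1$ is a dilate of $Q$.

Now let $M_1=M_2=M$ and $\lambda_1=\lambda_2>0$. Then $J$ vanishes at both endpoints. Integrate (7), and add the same identity with the indices exchanged, to get
$$\int_0^M(z_1-z_2)(z_2^{1-m}-z_1^{1-m})\,ds\le0 .$$
The integrand is positive wherever $z_1\ne z_2$. Hence $z_1=z_2$. ∎

**Proposition 6.** *Let $\rho_n$ be admissible of mass $M$, with $\rho_n\to\nu$ narrowly. Suppose that $0\le\lambda_n\to\lambda$ and*
$$\sup_nD_0[\rho_n]<\infty,\qquad D_{\lambda_n}[\rho_n]\Big(1+\int|x|^2\rho_n\Big)\to0 .$$
*Then either $\nu$ is a single Dirac mass, or $\nu$ is a translate of a $\lambda$-profile and the convergence holds in $L^1\cap L^m$.*

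*Proof.* By Lemma 2, $\nu=a\delta_{x_0}+V\,dx$. Assume $V\ne0$.

Every point that is not an atom has a neighbourhood of $\rho_n$-mass less than $\eta_0$ for large $n$. Near that point, Lemma 3 bounds $\rho_n^{m-1/2}$ in $H^1$ and $\rho_n$ in $L^{m+1}$. Since $m+1>2$, Rellich's theorem gives $\rho_n\to V$ in $L^2_{\rm loc}$ away from the atom.

Split $\rho_n$ by a smooth cutoff near such a point. The field of the near part converges locally in $L^2$ by Young's inequality. The field of the far part converges uniformly near the point. Since $\|\rho_n(w_n+\lambda_nx)\|_1\to0$, we obtain
$$\nabla V^m=V\nabla(K*\nu)-\lambda xV\quad\text{in }\mathbb R^d\setminus\{x_0\}.$$
Radial symmetry about $x_0$ forces $\lambda x_0=0$, so we may translate to $x_0=0$.

Near the origin $V$ is positive, and its pressure satisfies $p'(r)\le-\gamma a\,r^{1-d}$. If $a>0$, then $p\ge\gamma r^{2-d}$ for small $r$. This gives $V=S(p)\ge\gamma r^{-d}$, which is not integrable. Hence $a=0$.

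Now cover $\mathbb R^d$ by finitely many small balls and the exterior of a large ball. Lemma 3 bounds $\rho_n$ in $L^{m+1}(\mathbb R^d)$. Local convergence and tightness then give convergence in $L^1\cap L^m$. ∎

## 4. Proof of (A)

Suppose $M>M_c$ and $T=\infty$. Take $\rho_n=\hat\rho(s_n)$ from (P). These densities are centred with second moment one, so a subsequence converges narrowly to a centred measure. By Lemma 5 there is no profile of mass $M$. Proposition 6 therefore gives $\rho_n\to M\delta_0$.

Choose $r_n$ and $x_n$ such that
$$\int_{B(x_n,r_n)}\rho_n=\max_x\int_{B(x,r_n)}\rho_n=M-\eta_1 .$$
Then $r_n\to0$ and $x_n\to0$. The densities $\sigma_n=r_n^d\rho_n(x_n+r_n\,\cdot)$ satisfy
$$D_0[\sigma_n]\le Cr_n^{2d-2},\qquad\int|x|^2\sigma_n\le Cr_n^{-2}. \tag{8}$$

Fix $\delta>0$ and sum Lemma 4 over those $k\ge j$ with $2^k\le\delta/r_n$. This gives
$$\int_{|x|>2^j}\sigma_n\le C2^{-j}+C\delta^{2d-2}+\int_{|x-x_n|>\delta}\rho_n .$$
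Letting $n\to\infty$ and then $\delta\to0$ shows that $(\sigma_n)$ is tight.

A narrow limit has mass $M$ and gives mass at most $M-\eta_1$ to every open unit ball. It is therefore not a Dirac mass. Since $2d-4>0$, (8) allows us to apply Proposition 6 with $\lambda_n=0$. The limit is a translate of a $0$-profile of mass $M>M_c$, contradicting Lemma 5.

Thus $T<\infty$, and (K1) gives the divergence of the $L^m$ norm. ∎

## 5. Convergence when $M\le M_c$

We need a local smoothing estimate. Results of this type go back to [Su]; we prove the scale-invariant form used here.

**Lemma 7.** *For each $\delta>0$ there is $\eta(\delta,d,M)>0$ with the following property. If $0<\ell^d\le t$ and $\int_{B(x,\ell)}\rho(s)\le\eta$ for all $s\in[t-\ell^d,t]$, then $\rho(t)\le\delta\ell^{-d}$ a.e. on $B(x,\ell/2)$.*

*Proof.* Rescale to the cylinder $(0,1)\times B_1$. Put $\theta(s,y)=\min\{s^{1/d},1-|y|\}$ and $A=\operatorname{ess\,sup}\theta^d\rho<\infty$. It suffices to show that $A\le\delta':=2^{-d}\delta$.

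Suppose not. Choose a Lebesgue point $(s_0,y_0)$ where $\theta^d\rho>A/2$, and put $r=\frac12\theta(s_0,y_0)(\delta'/A)^{1/d}$. The solution $\tilde\rho(s,y)=r^d\rho(s_0+r^ds,y_0+ry)$ satisfies
$$\tilde\rho\le\delta'\ \text{ on }(-1,0)\times B_1,\qquad\tilde\rho(0,0)>2h,\qquad h:=2^{-d-2}\delta'.$$
Also $|\nabla\tilde c|\le C(\delta'+M)$ on $(-1,0)\times B_{1/2}$. There $v=(\tilde\rho-h)_+$ weakly satisfies
$$\partial_sv-\nabla\cdot\big(m\max\{\tilde\rho,h\}^{m-1}\nabla v\big)+\nabla\tilde c\cdot\nabla v\le\tilde\rho^2 .$$

This inequality is uniformly parabolic, with bounds depending only on $\delta,d,M$. The local maximum estimate for subsolutions [LSU, Ch. III, §8] gives, on $(-\frac12,0)\times B_{1/4}$,
$$v\le C\big(\|v\|_2+\|\tilde\rho^2\|_{d+2}\big)\le C\eta^{1/(d+2)},$$
with norms taken over $(-1,0)\times B_{1/2}$. For small $\eta$ this contradicts $v(0,0)>h$. ∎

### Narrow convergence for $M<M_c$

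By (K2), $\hat\rho(t)$ is bounded in $L^m$, so no limit point is a Dirac mass. Half of its mass lies in a fixed ball, so (K2) also gives $\lambda_\infty>0$. By (P), Proposition 6 and Lemma 5, $\hat\rho(t)$ converges narrowly to the unique $\lambda_\infty$-profile of mass $M$.

### Narrow convergence for $M=M_c$

Put $\epsilon_L(t)=\int_{|x|>L}\hat\rho(t)$. Apply Lemma 7 with $\ell=\min\{|x|/2,(t/2)^{1/d}\}$. Since $R$ is nondecreasing, we obtain

$$\rho(t,x)\le\delta\,(|x|^{-d}+t^{-1})\qquad\text{for }|x|\ge LR(t), \tag{9}$$

provided $\sup_{[t/2,t]}\epsilon_{L/2}$ is small in terms of $\delta$. Now $\epsilon_L\le L^{-2}$. So for large $L$, (9) holds for all $t>0$ with $\delta=\delta_L$, where $\delta_L\to0$ as $L\to\infty$. In particular, $\hat\rho(t)\le C\delta_L$ outside $B_L$ for $t\ge1$.

By (4), it follows that $\sup_{|x|>L}K*\hat\rho(t)\to0$ as $L\to\infty$, uniformly in $t\ge1$. Apply (K2) to $\hat\rho1_{B_L}$, which has mass $M_c-\epsilon_L$ and whose $L^m$ norm is bounded below. For large $L$ and $t\ge1$ this gives

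$$G\ge F[\hat\rho1_{B_L}]-\int_{|x|>L}\hat\rho\,(K*\hat\rho)\ge\gamma\,\epsilon_L, \tag{10}$$

with $\gamma$ independent of $L$.

Use $\Phi=(|x|-LR(t))_+^2$ in (5). We have $\partial_t\Phi\le0$. By symmetrisation and convexity of $\Phi$, also $\int\rho\nabla c\cdot\nabla\Phi\le0$. Hence, for $t\ge1$,
$$\frac d{dt}\int\rho\Phi\le2dR^{2-d}\int_{|x|>L}\hat\rho^m\le C\delta_L^{m-1}R^{2-d}G\le C\delta_L^{m-1}(R^2)' .$$
Integrating and dividing by $R(t)^2$ gives
$$\int(|x|-L)_+^2\hat\rho(t)\le\int(|x|-L)_+^2\hat\rho(1)+C\delta_L^{m-1}.$$

The second moments are therefore uniformly integrable. Every limit point is centred with second moment one, so it is not a Dirac mass. By (P), Proposition 6 and Lemma 5, $\hat\rho(t)\to Q$ narrowly and $\lambda_\infty=0$. In particular,

$$G(t)\to0,\qquad R(t)^d=o(t). \tag{11}$$

### Strong convergence

In either case let $V$ be the limit. It has no atoms. For small $\alpha$ and all large $s$, the mass of $\hat\rho(s)$ in every ball of radius $2\alpha$ is therefore at most $\eta(1,d,M)$.

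Put $\ell=\alpha R(t)$. If $\alpha$ is small and $t\ge1$, then (6) gives $s\ge t/2$ and $R(s)\ge R(t)/2$ for $s\in[t-\ell^d,t]$. Lemma 7 yields

$$\|\hat\rho(t)\|_\infty\le\alpha^{-d}\quad\text{for large }t. \tag{12}$$

Consequently the interaction energy of $\hat\rho(t)$ converges to that of $V$. Along the sequence in (P), the convergence is strong in $L^1\cap L^m$ by Proposition 6. So the monotone function $G$ tends to $F[V]$, and hence $\|\hat\rho(t)\|_m\to\|V\|_m$.

Uniform convexity gives convergence in $L^m$. Tightness and (12) give it in every $L^q$, $1\le q<\infty$. This proves the first assertion of (B).

For $M<M_c$, (6) gives $R^d/t\to d\lambda_\infty$. Thus $t\rho(t,t^{1/d}\,\cdot)$ converges to the $1/d$-profile of mass $M$. This proves (C). ∎

## 6. A Łojasiewicz inequality at $Q$

**Lemma 8.** *Let $\operatorname{supp}Q\subset B_L$. The kernel of $\mathcal Au=u-K*(S'(h_Q)u)$ on $L^2(B_L)$ is spanned by $\partial_1h_Q,\dots,\partial_dh_Q$.*

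*Proof.* This is the standard separation of variables argument. A kernel element extends to a solution of $-\Delta u=S'(h_Q)u$ on $\mathbb R^d$ that tends to zero at infinity. Let $u_j(r)$ be a spherical harmonic coefficient of degree $j$. For each $j$, the solutions regular at the origin form a one-dimensional space.

For $j=0$ this space is spanned by $rh_Q'+(d-2)h_Q$, which tends to $-(d-2)\mu_0\ne0$. Hence $u_0=0$.

For $j=1$ it is spanned by $v=-h_Q'>0$. This gives the stated kernel elements.

For $j\ge2$, suppose that $u_j>0$ near zero. Then
$$\big(r^{d-1}(u_j'v-u_jv')\big)'=\big(j(j+d-2)-(d-1)\big)r^{d-3}u_jv .$$
It follows that $u_j/v$ stays positive and increasing. But for large $r$ it is a multiple of $r^{1-j}$, a contradiction. ∎

**Proposition 9.** *Fix $A>0$ and $L$ with $\operatorname{supp}Q\subset B_L$. There are $\delta,C>0$ such that every admissible $\rho\le A$ of mass $M_c$ with $\|\rho-Q\|_1\le\delta$ satisfies*
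$$F[\rho]\le C\Big(D_0[\rho]+\int_{|x|>L}\rho\Big).$$

*Proof.* Write $D=D_0[\rho]$ and $\omega^2=D+\int_{|x|>L}\rho$. By (4), $c\to K*Q$ in $C^1(\mathbb R^d)$ as $\delta\to0$.

**Step 1: an identity.** For $p\ge0$ and $h\in\mathbb R$, put $g=p-h$, $\rho=S(p)$, and
$$E(p,h)=\int_h^p(s-h)S'(s)\,ds,\qquad\Theta(p,h)=\int_h^p(s-h)S(s)\,ds .$$
Both are nonnegative. On bounded sets of $(p,h)$,

$$\Theta\le CE,\qquad(\rho-S(h))^2\le CE,\qquad\rho g^2\le CE. \tag{13}$$

The first bound follows from $S\le CS'$. The second follows from $E=\int_h^p(S(p)-S(s))\,ds$ and the Lipschitz continuity of $S$. For the third, use convexity. If $h\ge p$, then $E\ge S'(p)g^2/2$. If $h<p$, then $E\ge\frac g2(\rho-S(h))\ge\frac12\rho g\min\{g/p,1\}$.

If also $h\ge h_Q(0)/2$, then $E\le Cg^2\le C\Theta$.

Now let $p$ be the pressure of $\rho$, and let $h=c-\mu$ for a constant $\mu$. Both $\Theta$ and $\operatorname{sgn}(g)\Theta$ are $C^1$ functions of $(\rho^m,h)$, and $\rho^m\in H^1$. Since $\partial_p\Theta=\rho g$ and $\partial_h\Theta=E-\rho g$, the chain rule gives

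$$\nabla\Theta=\rho g\,w+E\nabla c. \tag{14}$$

**Step 2: $\int_{B_L}E\le CD$.** Let $r$ be small, and choose $\mu$ to be a median of $c-p$ on $B_r$. For fixed $r$ we have $\mu\to\mu_0$ as $\delta\to0$. So $h\ge h_Q(0)/2$ on $B_r$ when $\delta$ is small.

The function $\operatorname{sgn}(g)\Theta$ has median zero on $B_r$. The $L^1$ Poincaré inequality, (13) and (14) give
$$\int_{B_r}E\le C\int_{B_r}\Theta\le Cr\int_{B_r}|\nabla\Theta|\le Cr\Big(\int_{B_r}E+D\Big),$$
with $C$ independent of $r$. Fix $r$ so small that $\int_{B_r}E\le CD$.

Let $X=\chi(|x|)\,x/\max\{r,|x|\}^d$, where $\chi$ is a smooth nonincreasing cutoff, equal to $1$ on $[0,L]$ and to $0$ beyond $2L$. Outside $B_r$ we have $\nabla\cdot X\le0$. For small $\delta$ we also have $-X\cdot\nabla c\ge\gamma|X|$ there. Testing (14) with $X$ gives
$$\gamma\int|X|E\le C\int_{B_r}E+\int|X|\rho|g||w|\le CD+C\Big(D\int|X|E\Big)^{1/2}.$$
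Hence $\int_{B_L}E\le CD$.

**Step 3: comparison with a stationary state.** For small $\delta$, the function $S(h)$ vanishes outside $B_L$. By Step 2 and (13), $\|\rho-S(h)\|_{L^1\cap L^2}\le C\omega$.

Take the dilate of $Q$ whose multiplier is $\mu$ instead of $\mu_0$. Choose a small translate $Q_*=S(h_*)$ of it, with $h_*=K*Q_*-\mu$, such that $u=h-h_*$ satisfies
$$\int u\,\partial_iQ=0\qquad(1\le i\le d).$$
This is possible by the implicit function theorem, since $\int\partial_jh_Q\,\partial_iQ=\frac{\delta_{ij}}d\int Q^2$.

By the same identity and Lemma 8, these conditions define a complement of $\ker\mathcal A$. As $\mathcal A$ is a compact perturbation of the identity, $\|u\|\le C\|\mathcal Au\|$ in $L^2(B_L)$. On the other hand,
$$\mathcal Au=K*(\rho-S(h))+K*\big(S(h)-S(h_*)-S'(h_Q)u\big).$$
Both $h$ and $h_*$ tend uniformly to $h_Q$ as $\delta\to0$. The right side therefore has norm at most $C\omega+o(1)\|u\|$. Thus $\|u\|_{L^2(B_L)}\le C\omega$.

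**Step 4: the energy.** With $U(s)=s^m/(m-1)$, we have $E(p,h_*)=U(\rho)-U(Q_*)-h_*(\rho-Q_*)$. Since $F[Q_*]=0$ and the masses agree,
$$F[\rho]=\int E(p,h_*)-\frac12\int(\rho-Q_*)\,K*(\rho-Q_*)\le\int E(p,h_*).$$
Outside $B_L$ we have $E(p,h_*)\le C\rho$. Inside $B_L$, the formula $\partial_hE=S(h)-\rho$ gives
$$E(p,h_*)\le E(p,h)+|\rho-S(h)||u|+Cu^2 .$$
Integration yields $F[\rho]\le C\omega^2$. ∎

## 7. The scale at critical mass

It remains to prove (3). Let $M=M_c$. Fix $L$ so large that:

- $\operatorname{supp}Q\subset B_{L/4}$ and $\epsilon_{L/2}\le M/2$;
- (10) holds;
- (9) holds for all $t>0$ with $\delta=1$ and with $L/2$ in place of $L$.

Since $\epsilon_{L/4}(t)\to0$, this last estimate also holds with $\delta=o(1)$ as $t\to\infty$.

Put $\xi=|x|t^{-1/d}$. Apply (4) to the density outside $B_{|x|/2}$. We obtain a bounded function $\beta(t)$, tending to zero at infinity, such that for $|x|\ge LR(t)$,

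$$\begin{aligned}\rho^{m-1}&\le\beta(t)|x|^{2-d}(1+\xi^{d-2}),\\ |\nabla c-\mathbf b|&\le\beta(t)|x|^{1-d}(1+\xi^{d-1}).\end{aligned} \tag{15}$$

Here $\mathbf b(x)=\int_{|y|<|x|/2}\nabla K(x-y)\rho(y)\,dy$. It has size at most $C|x|^{1-d}$ and radial component at most $-\gamma|x|^{1-d}$.

We use the bounded nondecreasing function
$$\varphi(s)=\int_0^{s_+}\sigma^{d-1}e^{-\sigma}\,d\sigma,\qquad\text{which satisfies }\varphi''\ge-\varphi'.$$

### Lower bound

Let $N\ge1$, let $t_1$ be large, and put $\ell=Nt_1^{1/d}$. By (11), $\ell\ge LR(t_1)$. For $0\le t\le t_1$ set
$$\Phi=\varphi\Big(\frac{|x|+Nt^{1/d}}\ell-2\Big).$$
This function is supported in $\{|x|\ge\ell\}$. There (15) gives $|\nabla c|+\rho^{m-1}/\ell\le Ct^{1/d-1}$, with $C$ independent of $N$ and $t_1$. Hence
$$\mathcal L\Phi\ge\ell^{-1}\varphi'\,t^{1/d-1}(N/d-C)\ge0$$
once $N$ is fixed large enough. By (5) and (10),
$$\int_{|x|>3Nt_1^{1/d}}\rho_0\le C\epsilon_L(t_1)\le CG(t_1).$$
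Integrating in $t_1$ and using (6) gives $\Lambda(t)\le C(1+R(t)^d)\le CR(t)^d$.

### Upper bound

Let $t_0$ be large, to be fixed independently of $t_1\ge t_0$, and put $\ell=t_1^{1/d}$. By (11), $LR(t)\le t^{1/d}\le\ell$ on $[t_0,t_1]$. On this interval set
$$\Phi=t_1\varphi\Big(\frac{|x|-LR(t)}\ell\Big)+t_1\varphi\Big(\frac{|x|-t^{1/d}}\ell\Big),\qquad\mathcal T(t)=\int\rho\Phi .$$

For $a=LR(t)$ or $a=t^{1/d}$, the corresponding summand has radial derivative $(|x|-a)_+^{d-1}e^{-(|x|-a)/\ell}$. Its Laplacian is at most $C|x|^{d-2}e^{-|x|/\ell}$. We have $\mathcal L\Phi=0$ for $|x|<LR$. For $|x|\ge LR$, (15) and $R'\ge0$ give
$$\begin{aligned}e^{|x|/\ell}\mathcal L\Phi&\le-(\xi-1)_+^{d-1}-\gamma1_{\{|x|>2LR\}}+C\beta(t)(1+\xi^{d-1})\\&\le-\gamma1_{\{|x|>2LR\}}+C\beta(t),\end{aligned}$$
provided $t_0$ is large.

Since $\Phi\ge\varphi(1)t_1$ for $|x|\ge2\ell$, the mass in that region is at most $C\mathcal T/t_1$. Using (10), we conclude that

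$$\mathcal T'\le-\gamma\epsilon_{2L}+C\beta G+C\mathcal T/t_1. \tag{16}$$

By Section 5, Proposition 9 applies to $\hat\rho(t)$, with radius $2L$, for a.e. large $t$. Since $D_0[\hat\rho]=\mathcal D+(d-2)^2G^2$ and $G\to0$, it gives
$$G\le C(\mathcal D+\epsilon_{2L}).$$
By (6), we also have $(R^dG)'\le-\mathcal D+d(d-2)G^2$. Add this to (16) and increase $t_0$ if necessary. The nonnegative function $\mathcal Y=\mathcal T+R^dG$ then satisfies
$$\mathcal Y'\le-\gamma G+C\mathcal Y/t_1\quad\text{on }[t_0,t_1].$$
Gronwall's lemma gives $\int_{t_0}^{t_1}G\le C\mathcal Y(t_0)$. By (6),
$$R(t_1)^d\le C(1+\mathcal T(t_0)).$$

Finally, let $\Psi=1+t_1\varphi(|x|/\ell)$. Uniformly in $t_1\ge1$, we have $\Psi\asymp1+\min\{|x|^d,t_1\}$ and $|\nabla\Psi|+|\Delta\Psi|\le C\Psi$. Both $\rho$ and $\nabla c$ are bounded on $[0,t_0]$. So (5) and Gronwall's lemma give
$$\mathcal T(t_0)\le2\int\Psi\rho(t_0)\le C\int\Psi\rho_0\le C\Lambda(t_1).$$

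This proves (3) for large $t$, and hence for all $t\ge1$.

The function $R$ is nondecreasing, and by (3) it has a finite limit exactly when $\int|x|^d\rho_0<\infty$. In that case the convergence $\hat\rho(t)\to Q$ shows that $\rho(t)$ converges to a dilate of $Q$. Otherwise, (12) gives $\|\rho(t)\|_\infty\le CR(t)^{-d}\to0$. This completes the proof of the theorem. ∎
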